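\documentclass[oneside,openany]{amsbook}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[chapter]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conventions}[theorem]{Conventions}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{chapter}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\K{\mathcal{K}}
\def\A{\mathcal{A}}
\def\cS{\mathcal{S}}
\def\G{\Gamma}
\def\eps{\varepsilon}
\def\wh{\widehat}
\def\ol{\overline}

\begin{document}
\frontmatter
\title{Links Which Are Not Concordant to Homology Boundary Links}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix $m\geq 2$ and $q\geq 1$. Let $\cS_N$ be the set of $m$-component links in $S^{2q+1}$ which are topologically concordant to a sublink of a homology boundary link with at most $N$ components. Thus $\cS_m$ consists of the links concordant to homology boundary links. It has been an open question whether every sublink of a homology boundary link lies in $\cS_m$, and whether every classical link with vanishing Milnor invariants does.

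We answer both questions in the negative. In every odd dimension, all of the inclusions
\[\cS_m\subsetneq \cS_{m+1}\subsetneq \cS_{m+2}\subsetneq\cdots\]
are strict. In $S^3$ we also find $(n)$-solvable links in $\cS_{m+1}\setminus\cS_m$ for every $n$. The obstruction comes from gluing a symmetric Poincar\'e pair to itself, using two coefficient systems which agree on its boundary.
\end{abstract}

\maketitle
\tableofcontents
\mainmatter

\chapter{Introduction}

\section{Introduction to link concordance}

\begin{definition}
An \emph{$m$-component link} $L\subset S^{2q+1}$, for $q\geq 1$, is an ordered, oriented, locally flat submanifold made up of $m$ copies of $S^{2q-1}$. We write $E_L$ for its exterior and $\pi_L:=\pi_1(E_L)$. Two links are \emph{concordant} if their corresponding components cobound disjoint locally flat copies of $S^{2q-1}\times I$ in $S^{2q+1}\times I$.

We call $L$ a \emph{boundary link} if its components bound disjoint Seifert manifolds, and a \emph{homology boundary link} if $\pi_L$ maps onto a free group of rank $m$.
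\qed\end{definition}

Boundary links are the links to which the methods of knot theory apply most directly, so one would like to know how much of link concordance they account for. In $S^3$ the first obstructions are Milnor's invariants \cite{Mil57}, which are preserved by concordance \cite{Cas75} and vanish for boundary links.

A boundary link group has an epimorphism to a free group which takes some set of meridians to a basis. Smythe \cite{Smy66} obtained homology boundary links by dropping the condition on meridians. Milnor's invariants vanish for these links too, and hence for their sublinks. A sublink of a homology boundary link need not itself be a homology boundary link. The importance of this wider class was brought out by Cochran \cite{Coc87}, Levine \cite{Lev89} and Cochran--Levine \cite{CL91}, in their work on homotopy theoretic concordance invariants.

Cochran and Orr \cite{CO93} then found homology boundary links, in the classical and higher odd dimensions, which are not concordant to boundary links. Other proofs were given by Livingston \cite{Liv90}, Gilmer--Livingston \cite{GL92} and Levine \cite{Lev94}. This left the possibility that homology boundary links were the right class to consider: perhaps every link with vanishing Milnor invariants is concordant to one.

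The closest recent work is that of Davis, Harvey and Park \cite{DHP23}. They record the state of the problem in $S^3$ as
\begin{equation}\label{eqn:chain}
\mathcal{BL}\subsetneq\mathcal{HBL}\subseteq\mathcal{SHBL}\subseteq\mathcal{M}.
\end{equation}
The first three terms are the links concordant to boundary links, to homology boundary links, and to sublinks of homology boundary links. The last is the links with vanishing Milnor invariants. They state as open both whether $\mathcal{HBL}=\mathcal{M}$ and whether $\mathcal{HBL}=\mathcal{SHBL}$, and give a conditional construction of a link in $\mathcal{M}\setminus\mathcal{SHBL}$. They also prove that the first inclusion remains strict arbitrarily deep in the solvable filtration of Cochran--Orr--Teichner \cite{COT03}, and that the first three classes coincide modulo $(0.5)$-solve-equivalence. An obstruction which separates $\mathcal{HBL}$ from $\mathcal{SHBL}$ must therefore lie beyond the level of algebraic concordance.

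Our purpose is to construct such an obstruction.

\section{Separating homology boundary links from their sublinks}

Here we state our results and describe how the proofs fit together. For a group $\pi$, let $\pi_\omega$ be the intersection of the terms of its lower central series.

\begin{theorem}[Theorem \ref{thm:main}]\label{thm:mainintro}
Let $q\geq 1$, $m\geq 2$ and $k\geq 1$. There is a smooth $m$-component link in $S^{2q+1}$ which is a sublink of a homology boundary link with $m+k$ components, but is not concordant to a sublink of any homology boundary link with fewer components. In particular, it is not concordant to a homology boundary link.
\end{theorem}

For $q=1$ this gives $\mathcal{HBL}\neq\mathcal{SHBL}$, and hence $\mathcal{HBL}\neq\mathcal{M}$. We make no claim about the last inclusion in (\ref{eqn:chain}). There are also examples at every depth of the solvable filtration.

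\begin{theorem}[Theorem \ref{thm:solvable}]\label{thm:solvableintro}
For all $m\geq 2$ and $n\geq 2$ there is an $(n)$-solvable $m$-component link in $S^3$ which is a sublink of a homology boundary link with $m+1$ components, but is not concordant to a homology boundary link.
\end{theorem}

One step of our proof uses Powell's chain complex approach to second order knot concordance \cite{Pow11}. He works with symmetric Poincar\'e pairs over the group ring of a semi-direct product whose module is tied to the first homology of the complex. He then shows that their $L^{(2)}$-signature defects depend only on the boundary, by gluing two pairs together, performing algebraic surgery, and applying the Higson--Kasparov theorem \cite[Chapter~10]{Pow11}. We apply this argument to two coefficient systems on the same manifold. Our coefficient group also lies in a semi-direct product, whose module is the first homology \emph{relative to the boundary}. No Blanchfield form or metaboliser has to be chosen. Since the argument is algebraic, we may also twist by a complex character, which is what allows us to treat all odd dimensions together.

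Chapter \ref{ch:construction} contains the geometry. From a suitable presentation of a group $G$, and elements $\eta_i\in G$, we build a link $L$ by infecting a slice link along the $\eta_i$. The gluing argument is in Chapter \ref{ch:signatures}. In Chapter \ref{ch:obstruction} we use it to show that the $\eta_i$ remain visible in every link $L'$ concordant to $L$. More exactly, $G$ and $\pi_{L'}$ map to a common group $\Pi$, and the classes of the $\eta_i$ in the Alexander modules of $\Pi$ come from $\pi_{L'}$. Detecting infection curves with $L^{(2)}$-signatures is an idea of \cite{COT04,CT07}, developed for links by Harvey \cite{Har08}.

In Chapter \ref{ch:torsion} we choose $G$. In the smallest case it is
\[G=\langle\, x,y,z \mid z^2xz^{-1}x^{-1}=[y,xyx^{-1}]\,\rangle .\]
The class of $z$ in the Alexander module is annihilated by $t-2$. We show that it stays non-zero in the Alexander module of $\Pi/\Pi_\omega$, whatever $\Pi$ may be. This is incompatible with $\pi_{L'}/(\pi_{L'})_\omega$ being free, as it is for a homology boundary link. Presentations of this kind are familiar from Baumslag's parafree groups \cite{Bau67} and Levine's algebraic closure \cite{Lev89}. A related use of elements which survive in every homology cobordism appears in Cha--Orr \cite{ChO13}.

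Chapter \ref{ch:solvable} proves Theorem \ref{thm:solvableintro}, using the same obstruction with a solvable coefficient group.

\begin{conventions}
We write $[g,h]=ghg^{-1}h^{-1}$, $\Lambda=\Q[t,t^{-1}]$ and $\eps=(-1)^{q+1}$. Throughout, $m\geq 2$ and $F$ is the free group on $x_1,\dots,x_m$. We abbreviate $x=x_1$ and $y=x_2$. Homology has integer coefficients unless others are shown. Locally flat submanifolds of codimension two have normal bundles, by \cite{KS75} and \cite[Section~9.3]{FQ90}, so their exteriors are compact manifolds.
\qed\end{conventions}

\chapter{A Link Associated to a Presentation}\label{ch:construction}

This chapter builds our links out of group theoretic data. The techniques are standard; compare \cite{Lev65,CL91}. We give details because the number of components matters, and because we shall need the manifolds which appear along the way.

\begin{definition}\label{defn:data}
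A \emph{set of data} with $k$ relations consists of:
\begin{description}
\item[(i)] a presentation $G=\langle x_1,\dots,x_m,z_1,\dots,z_k\mid r_1,\dots,r_k\rangle$, in which each $r_j$ reduces to $z_j$ when all the $x_i$ are set equal to $1$;
\item[(ii)] a number $\zeta\in\{1,e^{2\pi i/3}\}$, where $\zeta=1$ is permitted only if $q$ is odd; and
\item[(iii)] elements $\eta_1,\dots,\eta_s\in G$ with $\chi(\eta_i)=\zeta$ for all $i$.
\end{description}
Here $\chi\colon G\to U(1)$ is the character sending every $x_i$ to $\zeta$. It exists and is unique because, by (i), the $x_i$ are a basis of $H_1(G)\cong\Z^m$.
\qed\end{definition}

Let $F^+$ be the free group on the $x_i$ and the $z_j$.

\begin{lemma}\label{lemma:slice}
There is a smooth $(m+k)$-component link $L_0^+\subset S^{2q+1}$ with an epimorphism $\pi_{L_0^+}\to F^+$, whose first $m$ components $L_0$ bound disjoint smooth discs in $D^{2q+2}$ with the following properties. The exterior $W_0$ of the discs is homotopy equivalent to the presentation complex of $G$, the meridians of $L_0$ represent the $x_i$, and $\pi_{L_0^+}\to\pi_1(W_0)$ is the composite $\pi_{L_0^+}\to F^+\to G$.
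\end{lemma}

\begin{proof}
Let $\mathcal{H}$ be $D^{2q+2}$ with an orientable $1$-handle for each generator of $F^+$, so that $\pi_1(\partial\mathcal{H})=\pi_1(\mathcal{H})=F^+$. Take standard disjoint circles in $\partial\mathcal{H}$, one running once over each $1$-handle. Attach $2$-handles along the circles for $x_1,\dots,x_m$, and call the result $\mathcal{H}_1$.

Now isotope the remaining $k$ circles in $\partial\mathcal{H}_1$ by finger moves across the belt spheres of these $2$-handles. Seen in $\partial\mathcal{H}$, such a move multiplies the word represented by a circle by a conjugate of some $x_i^{\pm1}$. Any conjugate can be obtained, since the complement of the circles carries the fundamental group of $\partial\mathcal{H}$. By Definition \ref{defn:data}~(i), we can thus arrange that the circles represent $r_1,\dots,r_k$. Attach $2$-handles along them. We changed the circles only by an isotopy of $\partial\mathcal{H}_1$, so all the handles cancel and we obtain $D^{2q+2}$.

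Let $L_0^+$ consist of the belt spheres of the $m+k$ $2$-handles. Its exterior is the exterior of the attaching circles in $\partial\mathcal{H}$, whose fundamental group maps onto $F^+$. The discs for $L_0$ are the first $m$ cocores. Their exterior is $\mathcal{H}$ with $2$-handles attached along $r_1,\dots,r_k$.
\end{proof}

Next we describe the model for an infection. Let $T=S^1\times D^{2q}\subset S^{2q+1}$ be a standard neighbourhood of an unknotted circle.

\begin{lemma}\label{lemma:model}
There is a framed link of two null-homotopic $q$-spheres in $T$ which is a zero-framed Hopf link in $S^{2q+1}$, and has the following property. Let $V$ be obtained from $T\times I$ by attaching $(q+1)$-handles along this link in $T\times\{1\}$. Then the intersection form on $H_{q+1}(V;\Z[t,t^{-1}])$ has matrix
\[\lambda(t)=\begin{pmatrix} a(t)&1\\ \eps& a(t)\end{pmatrix},\qquad a(t)=(t-1)+\eps(t^{-1}-1).\]
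\end{lemma}

\begin{proof}
Choose two thin, unlinked, parallel copies of $T$ inside $T$. In each, take a small standard $q$-sphere, push a finger once around the circle factor, and pass its tip once through the sphere. When $q=1$, do this so as to obtain an untwisted Whitehead curve. The two resulting spheres are unknotted in $S^{2q+1}$ (by \cite{Hae61} if $q\geq 2$) and are split from each other. They therefore bound disjoint discs, which we use to frame them.

Choose an arc joining the spheres whose interior misses the discs. Now $T$ is the exterior of an unknotted $(2q-1)$-sphere, which the arc may be assumed to miss, so we can enlarge $T$ by an isotopy until it contains the arc. A finger move along the arc, ending in one crossing, produces a zero-framed Hopf link.

Undoing the three finger moves gives null-homotopies in $T\times I$. With the cores of the handles, these form two immersed spheres which are a basis of $H_{q+1}(V;\Z[t,t^{-1}])$. They meet once, and each has one double point, with double point loop $t^{\pm1}$. For suitable signs of the crossings and suitable lifts, the off-diagonal entries are thus as stated, and each diagonal entry is $t+\eps t^{-1}+e$ for some $e\in\Z$. At $t=1$ we recover the linking matrix of the Hopf link, so $e=-1-\eps$.
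\end{proof}

\begin{definition}\label{defn:link}
Given a set of data, choose disjoint circles in $E_{L_0^+}$ representing the conjugacy classes of $\eta_1,\dots,\eta_s$ in $G$. We may assume that they form a trivial link in $S^{2q+1}$. This is automatic if $q\geq2$, and is achieved by crossing changes among the circles if $q=1$. Identify a neighbourhood of each circle with $T$ in the standard way, and insert the framed link of Lemma \ref{lemma:model}.

In $S^{2q+1}$ these form a split union of zero-framed Hopf links, so surgery on them gives $S^{2q+1}$ again. It turns $L_0\subset L_0^+$ into new smooth links $L\subset L^+$. We call $L$ a \emph{link associated to the data}. We denote by $X_0$ the result of attaching the corresponding $2s$ handles to $W_0$. Thus $X_0$ is $W_0$ with $s$ copies of $V$ glued on, and
\[\partial X_0=E_L\cup\bigsqcup_m S^1\times D^{2q},\qquad X_0\simeq W_0\vee\bigvee_{2s}S^{q+1},\qquad \pi_1(X_0)=G.\]
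\qed\end{definition}

\begin{proposition}\label{prop:sublink}
The link $L^+$ is a homology boundary link with $m+k$ components.
\end{proposition}

\begin{proof}
Consider the trace of the surgeries, as a cobordism from $E_{L_0^+}$ to $E_{L^+}$. The attaching spheres are null-homotopic, so its fundamental group is $\pi_{L_0^+}$. Viewed from the other end, it is built on $E_{L^+}$ with handles of index $q+1\geq2$. Hence $\pi_{L^+}$ maps onto $\pi_{L_0^+}$, and so onto $F^+$.
\end{proof}

\chapter{Symmetric Poincar\'e Pairs and $L^{(2)}$-Signatures}\label{ch:signatures}

We recall the properties of $L^{(2)}$-signatures which we need, and then give the gluing argument. Readers who know \cite{COT03} can pass directly to Definition \ref{defn:signature}.

\begin{definition}
A group $\G$ is \emph{poly-torsion-free-abelian}, or PTFA, if it has a finite normal series with torsion-free abelian quotients. Such a group is torsion-free and amenable, and its subgroups are PTFA. Its group ring over a field is a left and right Ore domain; see \cite[Section~2]{COT03}. We write $\K$ for the skew field of fractions of $\C\G$, with the involution induced by $\ol{cg}=\ol{c}g^{-1}$.
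\qed\end{definition}

\begin{theorem}\label{thm:facts}
Let $\G$ be a countable PTFA group.
\begin{description}
\item[(i)] If $C$ is a finite complex of finitely generated free $\C\G$-modules and $\C\otimes_{\C\G}C$ is acyclic, then $\K\otimes_{\C\G}C$ is acyclic.
\item[(ii)] The $L^{(2)}$-signature is a homomorphism $\sigma^{(2)}\colon L^0(\K)\to\R$ on the Witt group of non-singular Hermitian forms. It is unchanged by induction from a subgroup. For the trivial group it is the ordinary signature. For $\G=\Z$ it is the average, over the unit circle, of the signatures obtained by evaluating a matrix for the form.
\item[(iii)] If $\theta$ is a non-singular Hermitian form on a finitely generated projective $\C\G$-module, then $\sigma^{(2)}(\K\otimes\theta)$ is the ordinary signature of $\C\otimes_{\C\G}\theta$.
\end{description}
\end{theorem}

Part (i) follows from Strebel's theorem \cite{Str74}, which holds over any field, as in \cite[Proposition~2.10]{COT03}. For (ii), see \cite[Section~5]{COT03}. Part (iii) is \cite[Proposition~5.12]{COT03}. It combines Atiyah's $L^{(2)}$-index theorem with the surjectivity of the assembly map $K_0(B\G)\to K_0(C^*\G)$, which is due to Higson and Kasparov \cite{HK01}. We take signatures of skew-Hermitian forms after multiplying them by $\sqrt{-1}$.

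\begin{definition}\label{defn:signature}
Let $X$ be a compact, connected, oriented topological $(2q+2)$-manifold. Let $\chi\colon\pi_1(X)\to U(1)$ be a character, and let $\psi\colon\pi_1(X)\to\G$ be a homomorphism to a countable PTFA group. Then $g\mapsto\chi(g)\psi(g)$ defines a homomorphism of rings with involution $\Z[\pi_1(X)]\to\C\G$. We write $\sigma^{(2)}(X,\chi\psi)$ for the $L^{(2)}$-signature of the resulting $\eps$-Hermitian intersection form on $H_{q+1}(X;\K)$, modulo its radical.
\qed\end{definition}

The next proof is the chain complex argument of \cite[Chapter~10]{Pow11}, with complex coefficients and without the assumption that the boundary is acyclic over $\K$.

\begin{proposition}\label{prop:gluing}
Suppose that $\partial X$ is connected, and that $\psi_0,\psi_1\colon\pi_1(X)\to\G$ agree on $\pi_1(\partial X)$. Then $\sigma^{(2)}(X,\chi\psi_0)=\sigma^{(2)}(X,\chi\psi_1)$.
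\end{proposition}

\begin{proof}
The two coefficient systems turn $(X,\partial X)$ into two symmetric Poincar\'e pairs over $\C\G$ with the same boundary. Their union is a $(2q+2)$-dimensional symmetric Poincar\'e complex. It is the chain complex of the double $Y=X\cup_{\partial X}-X$, with coefficients given by $\chi\psi_1$ on the first half and by $\chi\psi_0$ on the second. Since $2$ is invertible in $\C\G$, algebraic surgery below the middle dimension \cite[Part~I, Sections~3 and~4]{Ran80} makes this complex cobordant to a non-singular $\eps$-Hermitian form $\theta$ over $\C\G$.

The Witt class of $\K\otimes\theta$ is that of the intersection form on $H_{q+1}(Y;\K)$. Let $N$ be the image of $H_{q+1}(\partial X;\K)$ in this space. By duality and the Mayer--Vietoris sequence, $N^\perp$ is the sum of the images of the homology of the two halves. The form is Witt equivalent to the induced form on $N^\perp/N$, which is the orthogonal sum of the forms of the two halves modulo their radicals. Therefore
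\[\sigma^{(2)}(\K\otimes\theta)=\sigma^{(2)}(X,\chi\psi_1)-\sigma^{(2)}(X,\chi\psi_0).\]
The same reasoning applies after the augmentation $\C\G\to\C$. Both halves then have coefficient system $\chi$, so $\C\otimes\theta$ has signature zero. Now apply Theorem \ref{thm:facts}~(iii).
\end{proof}

We finish by calculating the signatures of the model. For $\xi\in U(1)$, let $\sigma(\xi)$ be the signature of the matrix $\lambda(\xi)$ of Lemma \ref{lemma:model}, and let $\ol{\sigma}$ be the average of $\sigma$ over the circle.

\begin{lemma}\label{lemma:values}
If $\zeta$ is as in Definition \ref{defn:data}, then $\lambda(\zeta)$ is non-singular and $\sigma(\zeta)\neq\ol{\sigma}$.
\end{lemma}

\begin{proof}
Put $\xi=e^{i\alpha}$. If $q$ is odd, the eigenvalues of $\lambda(\xi)$ are $2\cos\alpha-2\pm1$. So $\sigma(1)=0$, $\sigma(e^{2\pi i/3})=-2$ and $\ol{\sigma}=-4/3$. If $q$ is even, the eigenvalues of $\sqrt{-1}\,\lambda(\xi)$ are $-2\sin\alpha\pm1$. So $\sigma(e^{2\pi i/3})=-2$ and $\ol{\sigma}=0$.
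\end{proof}

\chapter{Extracting a Concordance Obstruction}\label{ch:obstruction}

We now show that the infection curves of Chapter \ref{ch:construction} constrain every link in the concordance class of $L$. We begin with two consequences of Stallings' theorem \cite{Sta65}. This says that a homomorphism which is an isomorphism on $H_1$ and onto on $H_2$ induces isomorphisms of all lower central quotients.

\begin{lemma}\label{lemma:extension}
Let $\Pi$ be a group with $H_2(\Pi)=0$, and let $e_1,\dots,e_m\in\Pi$ represent a basis of $H_1(\Pi)\cong\Z^m$. Let $\mathcal{N}$ be an inverse limit of nilpotent groups. Then any choice of images of the $e_i$ in $\mathcal{N}$ is realised by a unique homomorphism $\Pi\to\mathcal{N}$. This homomorphism is trivial on $\Pi_\omega$.
\end{lemma}

\begin{proof}
By Stallings' theorem, the lower central quotients of $\Pi$ are free nilpotent on the $e_i$. This proves the lemma for nilpotent $\mathcal{N}$, and uniqueness allows us to pass to the limit.
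\end{proof}

\begin{lemma}\label{lemma:generators}
If $J$ is a homology boundary link with $N$ components, then $\pi_J/(\pi_J)_\omega$ is free of rank $N$. If $L'$ is a sublink of $J$, then $\pi_{L'}/(\pi_{L'})_\omega$ is generated by $N$ elements.
\end{lemma}

\begin{proof}
Stallings' theorem applies to an epimorphism from $\pi_J$ to the free group of rank $N$. Free groups are residually nilpotent, so its kernel is $(\pi_J)_\omega$. The second statement follows because $\pi_J$ maps onto $\pi_{L'}$.
\end{proof}

\begin{definition}
Let $\psi\colon\Pi\to Q$ be a homomorphism, and put $R=\Q Q$. A \emph{derivation} from $\Pi$ to a left $R$-module is a map $\partial$ with $\partial(gh)=\partial g+\psi(g)\partial h$. Let $d\colon\Pi\to\Omega(\Pi,\psi)$ be the universal derivation. Thus $\Omega(\Pi,\psi)$ is the $R$-module with generators $dg$, for $g\in\Pi$, and relations $d(gh)=dg+\psi(g)dh$.
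\qed\end{definition}

\begin{theorem}\label{thm:obstruction}
Let $L$ be a link associated to a set of data, and let $L'$ be concordant to $L$. Then there are a group $\Pi$ and homomorphisms
\[G\longrightarrow\Pi\longleftarrow\pi_{L'}\]
with the following properties.
\begin{description}
\item[(i)] Both homomorphisms induce isomorphisms on $H_1$, and $H_2(G)=H_2(\Pi)=0$.
\item[(ii)] Let $\psi\colon\Pi\to Q$ be a homomorphism to a PTFA group, with $\psi(\eta_i)=1$ for all $i$. Then every $d\eta_i$ lies in the image of $\Omega(\pi_{L'},\psi)\to\Omega(\Pi,\psi)$.
\end{description}
\end{theorem}

\begin{proof}
Let $Z$ be the exterior of a concordance, and define
\[X:=X_0\cup_{E_L}Z,\qquad \Pi:=\pi_1(X).\]
The boundary of $X$ is $E_{L'}$ with $m$ copies of $S^1\times D^{2q}$ attached along their boundaries. So it is connected, and $\pi_{L'}\to\pi_1(\partial X)$ is onto. By Alexander duality, both link exteriors include into $Z$ by homology equivalences. Together with Lemma \ref{lemma:slice} and Definition \ref{defn:data}~(i), this gives
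\begin{equation}\label{eqn:acyclic}
H_*(X,X_0)=0\quad\text{and}\quad H_*\big(W_0,\textstyle\bigvee_m S^1\big)=0,
\end{equation}
where the circles represent the $x_i$. In particular, the meridians of either link are a basis of $H_1(X)$. Moreover $H_2(X_0)\cong H_2(X)$ is generated by spheres, so $H_2(G)=H_2(\Pi)=0$ by Hopf's theorem. This proves (i), and shows that $\chi$ extends to $\Pi$.

Let $\varphi\colon\Pi\to\G$ be any homomorphism to a countable PTFA group. We claim that
\begin{equation}\label{eqn:signature}
\sigma^{(2)}(X,\chi\varphi)=s\,\sigma(\zeta)+\big(\ol{\sigma}-\sigma(\zeta)\big)\cdot\#\{i\mid\varphi(\eta_i)\neq1\}.
\end{equation}
First, the two pairs in (\ref{eqn:acyclic}) are acyclic with coefficients in $\C$ twisted by $\chi$. This is clear if $\zeta=1$. Otherwise, their chain complexes over $\Z[\zeta]$ reduce, modulo the prime $1-\zeta$, to the untwisted complexes over $\mathbb{F}_3$, which are acyclic. By Nakayama's lemma they are acyclic after localising at this prime, and hence over $\C$.

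By Theorem \ref{thm:facts}~(i), both pairs are then acyclic over $\K$. Since $q+1\geq2$, it follows that $H_{q+1}(W_0;\K)=0$, and that the $2s$ spheres in the copies of $V$ are a basis of $H_{q+1}(X;\K)$. The copies of $V$ are disjoint, so the intersection form is
\[\bigoplus_{i=1}^s\lambda\big(\zeta\varphi(\eta_i)\big).\]
By Theorem \ref{thm:facts}~(ii), the $i$th summand has $L^{(2)}$-signature $\sigma(\zeta)$ if $\varphi(\eta_i)=1$. If not, then $\varphi(\eta_i)$ has infinite order, and we get the average of $\sigma(\zeta\xi)$ over $\xi\in U(1)$, which is $\ol{\sigma}$. This proves (\ref{eqn:signature}).

Now let $\psi$ be as in (ii), and let $C$ be the cokernel of $\Omega(\pi_{L'},\psi)\to\Omega(\Pi,\psi)$. As $C$ is a rational vector space, $C\rtimes Q$ is PTFA. Define homomorphisms $\psi_0,\psi_1\colon\Pi\to C\rtimes Q$ by
\[\psi_0(g)=(0,\psi(g)),\qquad \psi_1(g)=([dg],\psi(g)),\]
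and let $\G$ be the countable subgroup generated by their images. They agree on $\pi_{L'}$, and hence on $\pi_1(\partial X)$. By Proposition \ref{prop:gluing}, they give the same value in (\ref{eqn:signature}). Now $\psi_0$ kills every $\eta_i$, and $\ol{\sigma}\neq\sigma(\zeta)$ by Lemma \ref{lemma:values}. So $\psi_1$ kills every $\eta_i$ as well; that is, $[d\eta_i]=0$ in $C$.
\end{proof}

\begin{remark}
The module $C$ is $H_1(X,\partial X;\Q Q)$. The coefficient group is thus made from the homology of the very complex whose signature we take. For this reason we never have to calculate an invariant of the unknown link $L'$, or decide which of its representations extend over $X$.
\end{remark}

\chapter{Torsion in the Alexander Module}\label{ch:torsion}

In this chapter we prove Theorem \ref{thm:mainintro}. We need a group $G$ whose Alexander module has torsion which cannot be destroyed by passing to $\Pi/\Pi_\omega$.

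\begin{definition}
For a group $\pi$ with an epimorphism $\phi\colon\pi\to\Z=\langle t\rangle$, the \emph{Alexander module} is $\A(\pi):=H_1(\ker\phi;\Q)$. It is a $\Lambda$-module, with $t$ acting by conjugation. There is a natural exact sequence
\begin{equation}\label{eqn:crowell}
0\to\A(\pi)\to\Omega(\pi,\phi)\to\Lambda,
\end{equation}
with maps $[g]\mapsto dg$ and $dg\mapsto\phi(g)-1$. This is part of the homology sequence of the infinite cyclic cover of $B\pi$, relative to the fibre over the basepoint.
\qed\end{definition}

Each group for which we use this has first homology identified with $H_1(F)$. We always take $\phi(x_1)=t$ and $\phi(x_i)=1$ for $i\geq2$.

\begin{definition}\label{defn:group}
For $k\geq1$, let
\[G_k:=\big\langle\,x_1,\dots,x_m,z_1,\dots,z_k\ \big|\ z_j^2\,xz_j^{-1}x^{-1}\,[y,x^jyx^{-j}]^{-1},\ \ 1\leq j\leq k\,\big\rangle .\]
\qed\end{definition}

This presentation satisfies Definition \ref{defn:data}~(i). The module $\A(G_k)$ is generated by the classes of $x_2,\dots,x_m,z_1,\dots,z_k$. Since $y$ and $x^jyx^{-j}$ both lie in $\ker\phi$, its defining relations are $(2-t)[z_j]=0$. So
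\begin{equation}\label{eqn:module}
\A(G_k)\cong\Lambda^{m-1}\oplus\big(\Lambda/(t-2)\big)^k .
\end{equation}
The commutators in the relations leave no trace in this module. Their purpose is to protect its torsion. To explain how, we introduce the power series rings
\[A=\Q[[u-1]],\qquad B=\Q[[v-1]],\qquad O=\Q[[u-1,v-1]],\]
and let $AB\subset O$ be the subring of \emph{finite} sums $\sum a_l b_l$ with $a_l\in A$ and $b_l\in B$. Note that $2-uv$ is a unit of $O$.

\begin{lemma}\label{lemma:rank}
The elements $f_j=(v^j-u^j)/(2-uv)$, for $j\geq1$, are linearly independent over $\Q$ in $O/AB$.
\end{lemma}

\begin{proof}
Suppose that $f=\sum c_jf_j$ equals $\sum_{l=1}^r a_lb_l$, with $r$ minimal. Then the $a_l$ are linearly independent, and so are the $b_l$. Write $b_l=\sum_n b_{l,n}(v-1)^n$. The coefficient of $(v-1)^n$ in $f$ is $\sum_l b_{l,n}a_l$, and it is a rational function of $u$. The vectors $(b_{1,n},\dots,b_{r,n})$ span $\Q^r$, because the $b_l$ are independent. Hence every $a_l$ is a rational function, and by symmetry so is every $b_l$.

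It follows that $p_1(u)p_2(v)f$ is a polynomial for some non-zero polynomials $p_1$ and $p_2$. The irreducible polynomial $2-uv$ does not divide $p_1(u)p_2(v)$, so it divides $\sum c_j(v^j-u^j)$. Substituting $v=2/u$ gives $\sum c_j(2^ju^{-j}-u^j)=0$, and so all the $c_j$ vanish.
\end{proof}

\begin{proposition}\label{prop:injective}
Let $G_k\to\Pi$ induce an isomorphism on $H_1$, and suppose that $H_2(\Pi)=0$. Then $\A(G_k)\to\A(\Pi/\Pi_\omega)$ is injective.
\end{proposition}

\begin{proof}
Let $H$ be the Heisenberg group $A\times B\times O$, with multiplication
\[(a,b,c)(a',b',c')=(a+a',\,b+b',\,c+c'+ab').\]
The commutator of these two elements is $(0,0,ab'-a'b)$. Let $t$ act on $H$ by $(a,b,c)\mapsto(ua,vb,uvc)$, and put $\mathcal{N}=H\rtimes\langle t\rangle$. If we reduce all coordinates modulo $(u-1)^n$ and $(v-1)^n$, then $t$ acts unipotently on each of them. So $\mathcal{N}$ is an inverse limit of nilpotent groups.

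For $2\leq i\leq m$, Lemma \ref{lemma:extension} gives a homomorphism $\theta_i\colon\Pi/\Pi_\omega\to\mathcal{N}$ which sends $x_1$ to $t$, sends $x_i$ to $(1,1,0)$, and kills the other $x_l$. It covers $\phi$, and so takes $\ker\phi$ into $H$. The first coordinate is a homomorphism $H\to A$, and the third is a homomorphism $H\to O/AB$. We therefore obtain $\Lambda$-linear maps
\[\alpha_i\colon\A(\Pi/\Pi_\omega)\to A,\qquad \gamma_i\colon\A(\Pi/\Pi_\omega)\to O/AB,\]
where $t$ acts by $u$ and by $uv$ respectively.

We calculate $\theta_i$ on the $z_j$, using the uniqueness in Lemma \ref{lemma:extension} for the group $G_k$. If $i\geq3$, then $\theta_i(y)=1$, so setting $z_j=1$ satisfies the relations. Hence $\theta_i(z_j)=1$. If $i=2$, then
\[\theta_2([y,x^jyx^{-j}])=(0,0,v^j-u^j).\]
For $z=(0,0,c)$ we have $z^2tz^{-1}t^{-1}=(0,0,(2-uv)c)$. Hence $\theta_2(z_j)=(0,0,f_j)$.

Now suppose that $\sum_{i\geq2}p_i(t)[x_i]+\sum_j c_j[z_j]$ maps to zero, where $p_i\in\Lambda$ and $c_j\in\Q$. Applying $\alpha_i$ gives $p_i(u)=0$, so $p_i=0$. Applying $\gamma_2$ then gives $\sum c_jf_j\in AB$. By Lemma \ref{lemma:rank}, all the $c_j$ are zero.
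\end{proof}

\begin{theorem}\label{thm:main}
Let $q\geq1$, $m\geq2$ and $k\geq1$. There is a smooth $m$-component link $L\subset S^{2q+1}$ such that:
\begin{description}
\item[(i)] $L$ is a sublink of a homology boundary link with $m+k$ components; and
\item[(ii)] if $L'$ is concordant to $L$, then $\pi_{L'}/(\pi_{L'})_\omega$ cannot be generated by fewer than $m+k$ elements.
\end{description}
Consequently $L$ is not concordant to a sublink of a homology boundary link with fewer than $m+k$ components.
\end{theorem}

\begin{proof}
Take $G=G_k$ and $\zeta=e^{2\pi i/3}$, and let the $\eta_i$ be the elements
\[x_2,\ \dots,\ x_m,\quad z_1y,\ \dots,\ z_ky .\]
Each $z_j$ is null-homologous in $G_k$, so $\chi$ takes the value $\zeta$ on all of these, and we have a set of data. Let $L$ be an associated link. Then (i) is Proposition \ref{prop:sublink}.

Let $L'$ be concordant to $L$, let $\Pi$ be given by Theorem \ref{thm:obstruction}, and write $\ol{\pi}=\pi_{L'}/(\pi_{L'})_\omega$. The $\eta_i$ lie in $\ker\phi$, so we may apply Theorem \ref{thm:obstruction}~(ii) with $\psi=\phi$. By (\ref{eqn:crowell}), their classes lie in the image of $\A(\pi_{L'})\to\A(\Pi)$. These classes generate $\A(G_k)$. So by Proposition \ref{prop:injective}, the image of
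\[\A(\ol{\pi})\to\A(\Pi/\Pi_\omega)\]
contains a submodule isomorphic to $\A(G_k)$.

Suppose that $\ol{\pi}$ has $N$ generators. After Nielsen transformations, $\phi$ sends one of them to $t$ and kills the rest, so $\A(\ol{\pi})$ has $N-1$ generators. Since $\Lambda$ is a principal ideal domain, the same is true of every submodule of a quotient of $\A(\ol{\pi})$, and in particular of $\A(G_k)$. By (\ref{eqn:module}), the vector space $\A(G_k)/(t-2)\A(G_k)$ has dimension $m-1+k$. Therefore $N\geq m+k$, which proves (ii).

The last statement follows from (ii) and Lemma \ref{lemma:generators}.
\end{proof}

\chapter{Highly Solvable Examples}\label{ch:solvable}

This chapter is devoted to Theorem \ref{thm:solvableintro}, so from now on $q=1$. We use the solvable filtration of \cite{COT03} in the form given for links in \cite[Section~2]{DHP23}. The derived series of a group $G$ is $G^{(0)}=G$, $G^{(i+1)}=[G^{(i)},G^{(i)}]$.

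\begin{definition}
An $m$-component link in $S^3$ is \emph{$(n)$-solvable} if its zero surgery bounds a smooth, compact, oriented $4$-manifold $W$ with the following properties. The meridians are a basis of $H_1(W)\cong\Z^m$. The group $H_2(W)$ has a basis of connected embedded surfaces $\Sigma_i,\Sigma_i'$ with trivial normal bundles, which are disjoint except that $\Sigma_i$ meets $\Sigma_i'$ transversely in one point. The fundamental groups of these surfaces map into $\pi_1(W)^{(n)}$.
\qed\end{definition}

The first lemma is a familiar property of infection; compare \cite{COT04}.

\begin{lemma}\label{lemma:solvable}
If every $\eta_i$ lies in $G^{(n)}$, then the associated link $L$ is $(n)$-solvable.
\end{lemma}

\begin{proof}
Take $W=X_0$. Since $H_1(E_L)\to H_1(X_0)$ is an isomorphism, $\partial X_0$ is the zero surgery on $L$. The group $H_2(X_0)$ is the direct sum of the second homology groups of the copies of $V$, each of which has the hyperbolic intersection form $\lambda(1)$. Represent a hyperbolic basis by connected embedded surfaces in $V$, and add tubes until they meet in just one point. Their fundamental groups map into the image of $\pi_1(V)\cong\Z$, which is generated by a conjugate of $\eta_i$.
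\end{proof}

Fix $n\geq2$. We next set up the coefficient group. Let $S=F/F^{(n)}$, and let $S_j$ be its largest torsion-free nilpotent quotient of class at most $j$. Define
\[Q:=\varprojlim S_j,\qquad R:=\Q Q,\qquad \wh{R}:=\varprojlim R/I^j,\]
where $I$ now denotes the augmentation ideal of $R$. The map $\phi$ extends over $Q$ through $S_1=\Z^m$. Let $Q_0\subset Q$ be its kernel, and put $R_0=\Q Q_0$, so that $R=\bigoplus_{i\in\Z}x^iR_0$.

\begin{lemma}\label{lemma:Q}
The group $Q$ is PTFA, and the maps $S\to Q$ and $R\to\wh{R}$ are injective. The elements $y_i:=x^{-i}yx^{i}$, for $i\in\Z$, are linearly independent in $H_1(Q_0;\Q)$.
\end{lemma}

\begin{proof}
The isolators of the derived subgroups of $S_j$ form a normal series of length at most $n$ with torsion-free abelian quotients. Hence $\prod S_j$ is PTFA, and so is its subgroup $Q$. Free solvable groups are residually torsion-free nilpotent \cite{Gru57}, so $S$ embeds in $Q$. A non-zero element of $R$ has non-zero image in some $\Q S_j$, and in that ring the powers of the augmentation ideal intersect in zero \cite{Jen55}. So $\bigcap I^j=0$.

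Finally, map $F$ to $A\rtimes\langle t\rangle$, where $t$ acts by $u$, by sending $x$ to $t$, sending $y$ to $1\in A$, and killing the other generators. The target is an inverse limit of torsion-free nilpotent metabelian groups, so this induces a homomorphism from $Q$. It takes $Q_0$ into $A$, and takes the $y_i$ to the linearly independent elements $u^{-i}$.
\end{proof}

Two calculations in group rings will replace Lemma \ref{lemma:rank}.

\begin{lemma}\label{lemma:powers}
Let $J$ be the augmentation ideal of $R_0$, and let $D\geq1$. If a finite sum $\sum_i(y_i-1)^Dp_i$ vanishes, where $p_i\in R_0$, then every $p_i$ lies in $J^D$.
\end{lemma}

\begin{proof}
If not, there are $h<D$ and an index $l$ such that all the $p_i$ lie in $J^h$ and $p_l\notin J^{h+1}$. In the graded ring $\bigoplus J^j/J^{j+1}$, let $Y_i$ be the class of $y_i-1$ in degree one, and let $P_i$ be the class of $p_i$ in degree $h$. Then $\sum Y_i^DP_i=0$ and $P_l\neq0$.

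By Lemma \ref{lemma:Q} there is a homomorphism $\kappa\colon Q_0\to\Q$ with $\kappa(y_l)=1$ and $\kappa(y_i)=0$ for $i\neq l$. The linear map $g\mapsto\kappa(g)g$ on $R_0$ satisfies the Leibniz rule, so it takes $J^{j+1}$ into $J^j$. It therefore induces an operator $\nabla$ of degree $-1$ on the graded ring, again satisfying the Leibniz rule, with $\nabla Y_l=1$ and $\nabla Y_i=0$ for $i\neq l$.

Let $e\geq0$ be the largest integer with $\nabla^eP_l\neq0$. For $i\neq l$ we have $\nabla^{D+e}(Y_i^DP_i)=Y_i^D\nabla^{D+e}P_i=0$, since $D>h$. On the other hand,
\[\nabla^{D+e}(Y_l^DP_l)=\binom{D+e}{D}\,D!\;\nabla^eP_l\neq0 .\]
This contradicts $\sum Y_i^DP_i=0$.
\end{proof}

\begin{lemma}\label{lemma:fractions}
Let $D\geq 1$, $c\in R$ and $0\neq\delta\in R_0$. Suppose that some $\beta\in\wh{R}$ satisfies
\[(2-x)\beta=(y-1)^Dc\quad\text{and}\quad\delta\beta\in R.\]
Then $c\in I^D$.
\end{lemma}

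\begin{proof}
Put $\gamma=(y-1)^Dc$ and $c'=\delta\beta$. By the Ore condition there are $a,b\in R$ with $a\neq0$ and $a\delta=b(2-x)$. Then $ac'=b\gamma$ in $\wh{R}$, and hence in $R$.

We now work in a different completion, the skew Laurent series ring $R_0((x))$. It is a domain containing $R$, in which $2-x$ has inverse $\sum_{j\geq0}2^{-j-1}x^j$. In this ring $b=a\delta(2-x)^{-1}$, and cancelling $a$ gives
\[c'=\delta(2-x)^{-1}\gamma .\]
Write $\gamma=\sum_i x^i\gamma_i$ with $\gamma_i\in R_0$. For large $j$, the term of degree $j$ on the right is $2^{-j-1}\,\delta\,x^j\sum_i2^i\gamma_i$. Since $c'$ has only finitely many terms, we conclude that $\sum_i2^i\gamma_i=0$.

If $c=\sum_i x^ip_i$ with $p_i\in R_0$, then $\gamma_i=(y_i-1)^Dp_i$. Lemma \ref{lemma:powers}, applied to the elements $2^ip_i$, shows that every $p_i$ lies in $J^D$. So $c\in I^D$.
\end{proof}

\begin{theorem}\label{thm:solvable}
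For all $m\geq2$ and $n\geq2$ there is an $(n)$-solvable $m$-component link in $S^3$ which is a sublink of a homology boundary link with $m+1$ components, but is not concordant to a homology boundary link.
\end{theorem}

\begin{proof}
We first choose the data. Take $\eta_1\in F^{(n)}\setminus F^{(n+1)}$. By the Magnus embedding theorem \cite{Mag39}, some Fox derivative $\partial\eta_1/\partial x_p$ has non-zero image in $\Z S\subset R$. By Lemma \ref{lemma:Q}, we can choose $D\geq 1$ such that
\begin{equation}\label{eqn:depth}
\partial\eta_1/\partial x_p\notin I^D .
\end{equation}
Let $w=[y,[y,\dots,[y,\eta_1]\dots]]\in F^{(n)}$, where $y$ appears $D$ times, and put
\[G=\langle\,x_1,\dots,x_m,z\mid z^2xz^{-1}x^{-1}w^{-1}\,\rangle .\]
Choose $g_i\in F^{(i)}\setminus F^{(n)}$ for $1\leq i\leq n-1$, and define
\[\eta_2=[g_{n-1},[\dots,[g_1,z]\dots]],\qquad \delta=(g_{n-1}-1)\cdots(g_1-1)\in R_0 .\]
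Since $R_0$ is a domain and $S$ embeds in $Q$, we have $\delta\neq0$. Since $z\in G^{(1)}$, we have $\eta_2\in G^{(n)}$. Take $\zeta=1$, and let $L$ be a link associated to these data. By Lemma \ref{lemma:solvable} and Proposition \ref{prop:sublink}, it is $(n)$-solvable and is a sublink of a homology boundary link with $m+1$ components.

Suppose that $L$ is concordant to a homology boundary link $L'$, and let $\Pi$ be given by Theorem \ref{thm:obstruction}. By Lemma \ref{lemma:extension}, the map $F\to Q$ extends to a homomorphism $\psi\colon\Pi\to Q$ which kills $\Pi_\omega$. As $\psi(w)=1$, the uniqueness of the extension over $G$ gives $\psi(z)=1$. Thus $\psi(\eta_1)=\psi(\eta_2)=1$.

The group $\wh{R}\rtimes\varprojlim(1+I/I^j)$, with the action by left multiplication, is an inverse limit of nilpotent groups. So Lemma \ref{lemma:extension} also shows that a derivation $\Pi\to\wh{R}$, with respect to $\psi$, may be prescribed freely on any $m$ elements representing a basis of $H_1(\Pi)$, and that every such derivation vanishes on $\Pi_\omega$.

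By Lemma \ref{lemma:generators}, there are elements $e_1,\dots,e_m\in\pi_{L'}$ which generate it modulo $(\pi_{L'})_\omega$. They represent a basis of $H_1(\Pi)$. Theorem \ref{thm:obstruction}~(ii) says that $d\eta_1$ and $d\eta_2$ are $R$-linear combinations of the $de_l$ and of elements $dg$ with $g\in(\pi_{L'})_\omega$. Hence there are $c_{il}\in R$ such that
\begin{equation}\label{eqn:coefficients}
\partial\eta_i=\sum_{l=1}^m c_{il}\,\partial e_l\qquad(i=1,2)
\end{equation}
for every derivation $\partial\colon\Pi\to\wh{R}$. The point is that the $c_{il}$ lie in $R$, and not merely in $\wh{R}$.

Apply (\ref{eqn:coefficients}) first to the derivation extending $\partial/\partial x_p$. By (\ref{eqn:depth}), there is an index $l$ with $c_{1l}\notin I^D$. Next apply it to the derivation with $\partial e_l=1$ and $\partial e_j=0$ for $j\neq l$, so that $\partial\eta_i=c_{il}$. For $h\in\ker\psi$ and any $g$, we have $\partial(ghg^{-1})=\psi(g)\partial h$, and so $\partial[g,h]=(\psi(g)-1)\partial h$. The relation of $G$ and the definition of $\eta_2$ therefore give
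\[(2-x)\,\partial z=(y-1)^Dc_{1l}\quad\text{and}\quad\delta\,\partial z=c_{2l}\in R .\]
By Lemma \ref{lemma:fractions}, $c_{1l}\in I^D$. This contradiction completes the proof.
\end{proof}

\backmatter
\begin{thebibliography}{COT04}

\bibitem[Bau67]{Bau67} G.~Baumslag, \emph{Groups with the same lower central sequence as a relatively free group. I. The groups}, Trans. Amer. Math. Soc. \textbf{129} (1967), 308--321.

\bibitem[Cas75]{Cas75} A.~J. Casson, \emph{Link cobordism and Milnor's invariant}, Bull. London Math. Soc. \textbf{7} (1975), 39--40.

\bibitem[ChO13]{ChO13} J.~C. Cha and K.~E. Orr, \emph{Hidden torsion, 3-manifolds, and homology cobordism}, J. Topol. \textbf{6} (2013), 490--512.

\bibitem[Coc87]{Coc87} T.~D. Cochran, \emph{Link concordance invariants and homotopy theory}, Invent. Math. \textbf{90} (1987), 635--645.

\bibitem[CL91]{CL91} T.~D. Cochran and J.~P. Levine, \emph{Homology boundary links and the Andrews--Curtis conjecture}, Topology \textbf{30} (1991), 231--239.

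\bibitem[CO93]{CO93} T.~D. Cochran and K.~E. Orr, \emph{Not all links are concordant to boundary links}, Ann. of Math. (2) \textbf{138} (1993), 519--554.

\bibitem[COT03]{COT03} T.~D. Cochran, K.~E. Orr and P.~Teichner, \emph{Knot concordance, Whitney towers and $L^2$-signatures}, Ann. of Math. (2) \textbf{157} (2003), 433--519.

\bibitem[COT04]{COT04} T.~D. Cochran, K.~E. Orr and P.~Teichner, \emph{Structure in the classical knot concordance group}, Comment. Math. Helv. \textbf{79} (2004), 105--123.

\bibitem[CT07]{CT07} T.~D. Cochran and P.~Teichner, \emph{Knot concordance and von Neumann $\rho$-invariants}, Duke Math. J. \textbf{137} (2007), 337--379.

\bibitem[DHP23]{DHP23} C.~W. Davis, S.~Harvey and J.~Park, \emph{Concordance to boundary links and the solvable filtration}, arXiv:2305.11268.

\bibitem[FQ90]{FQ90} M.~H. Freedman and F.~Quinn, \emph{Topology of 4-manifolds}, Princeton Mathematical Series 39, Princeton University Press, 1990.

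\bibitem[GL92]{GL92} P.~Gilmer and C.~Livingston, \emph{The Casson--Gordon invariant and link concordance}, Topology \textbf{31} (1992), 475--492.

\bibitem[Gru57]{Gru57} K.~W. Gruenberg, \emph{Residual properties of infinite soluble groups}, Proc. London Math. Soc. (3) \textbf{7} (1957), 29--62.

\bibitem[Hae61]{Hae61} A.~Haefliger, \emph{Plongements diff\'erentiables de vari\'et\'es dans vari\'et\'es}, Comment. Math. Helv. \textbf{36} (1961), 47--82.

\bibitem[Har08]{Har08} S.~Harvey, \emph{Homology cobordism invariants and the Cochran--Orr--Teichner filtration of the link concordance group}, Geom. Topol. \textbf{12} (2008), 387--430.

\bibitem[HK01]{HK01} N.~Higson and G.~Kasparov, \emph{$E$-theory and $KK$-theory for groups which act properly and isometrically on Hilbert space}, Invent. Math. \textbf{144} (2001), 23--74.

\bibitem[Jen55]{Jen55} S.~A. Jennings, \emph{The group ring of a class of infinite nilpotent groups}, Canad. J. Math. \textbf{7} (1955), 169--187.

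\bibitem[KS75]{KS75} R.~C. Kirby and L.~C. Siebenmann, \emph{Normal bundles for codimension 2 locally flat imbeddings}, Geometric topology, Lecture Notes in Math. 438, Springer, 1975, 310--324.

\bibitem[Lev65]{Lev65} J.~P. Levine, \emph{A characterization of knot polynomials}, Topology \textbf{4} (1965), 135--141.

\bibitem[Lev89]{Lev89} J.~P. Levine, \emph{Link concordance and algebraic closure. II}, Invent. Math. \textbf{96} (1989), 571--592.

\bibitem[Lev94]{Lev94} J.~P. Levine, \emph{Link invariants via the eta invariant}, Comment. Math. Helv. \textbf{69} (1994), 82--119.

\bibitem[Liv90]{Liv90} C.~Livingston, \emph{Links not concordant to boundary links}, Proc. Amer. Math. Soc. \textbf{110} (1990), 1129--1131.

\bibitem[Mag39]{Mag39} W.~Magnus, \emph{On a theorem of Marshall Hall}, Ann. of Math. (2) \textbf{40} (1939), 764--768.

\bibitem[Mil57]{Mil57} J.~Milnor, \emph{Isotopy of links}, Algebraic geometry and topology, Princeton University Press, 1957, 280--306.

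\bibitem[Pow11]{Pow11} M.~Powell, \emph{A second order algebraic knot concordance group}, arXiv:1109.0761.

\bibitem[Ran80]{Ran80} A.~Ranicki, \emph{The algebraic theory of surgery. I, II}, Proc. London Math. Soc. (3) \textbf{40} (1980), 87--192 and 193--283.

\bibitem[Smy66]{Smy66} N.~Smythe, \emph{Boundary links}, Topology Seminar (Wisconsin, 1965), Ann. of Math. Studies 60, Princeton University Press, 1966, 69--72.

\bibitem[Sta65]{Sta65} J.~Stallings, \emph{Homology and central series of groups}, J. Algebra \textbf{2} (1965), 170--181.

\bibitem[Str74]{Str74} R.~Strebel, \emph{Homological methods applied to the derived series of groups}, Comment. Math. Helv. \textbf{49} (1974), 302--332.

\end{thebibliography}
\end{document}
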